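\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PL}{PL}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The weak Tits alternative on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Ghys--Margulis alternative from the circle to actions on the real line with finite local complexity. As an application, we prove Linnell's conjecture for all subgroups of the simple left-orderable groups of Hyde--Lodha and Matte Bon--Triestino. For $C^1$ actions whose local patterns have zero entropy, we show that two independent random walks generate a free group outside an event of exponentially small probability.

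\noindent{\bf Keywords.} Tits alternative, left-orderable group, ping-pong, random walk.

\noindent{\bf MSC classes:} 20F60, 37B05, 37E05, 60G50
\end{abstract}

\maketitle

\section{Introduction}

Margulis proved that a group of circle homeomorphisms with no invariant probability measure contains the free group $F_2$ of rank two \cite{Mar}. This had been conjectured by Ghys, who found a second proof \cite{Ghys}. The theorem has since acquired a probabilistic form: two long independent random products play ping-pong with probability exponentially close to one. This is due to Gilabert Vio for proximal groups of diffeomorphisms \cite{GV}, and to Choi for arbitrary homeomorphisms \cite{Choi}. Malicet and Militon extended Margulis' theorem to locally monotone homeomorphisms of compact subsets of $\R$ \cite{MM}.

All of these results use the compactness of the space. On the line, the corresponding problem is a conjecture of Linnell \cite[Conjecture 1.1]{Lin}, which is also Question 7 in Navas' list \cite{Nav}.

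\begin{quote}
Is every left-orderable group without nonabelian free subgroups locally indicable?
\end{quote}

Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups surjects onto $\Z$, and that a countable group is left-orderable exactly when it embeds in $\Homeo_+(\R)$. Morris gave a positive answer for amenable groups \cite{Mor}. Margulis' theorem handles the actions on $\R$ that are lifted from the circle.

The difficulty lies in the actions that neither preserve a Radon measure nor come from the circle. Some finitely generated groups have only this kind of action without global fixed points. The first examples were the simple groups $G_\rho$ of Hyde and Lodha \cite{HL,HLNR} and the simple groups $\mathsf T(\varphi)$ of Matte Bon and Triestino \cite{MBT}. The group $\mathsf T(\varphi)$ contains $F_2$ because it contains the lift of Thompson's group $T$, but this says nothing about its subgroups. These examples share the following feature.

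\begin{dfn}
A map $g\in\Homeo_+(\R)$ has \emph{finite local complexity} if there are only finitely many distinct maps among
\[
[0,1]\ni t\mapsto g(t+n)-n \qquad (n\in\Z).
\]
Such maps form a group, denoted by $\mathcal F$.
\end{dfn}

The lifts of circle homeomorphisms are the elements of $\mathcal F$ with a single local pattern. Our first result allows any finite number of patterns, arranged in any way, and assumes no regularity.

\begin{theorem}\label{thm:line}
Let $G$ be a finitely generated subgroup of $\mathcal F$ with no global fixed point in $\R$. Then $G$ contains $F_2$ or surjects onto $\Z$.
\end{theorem}

\begin{corollary}\label{cor:linnell}
Let $G$ be a subgroup of $\mathcal F$ whose elements are piecewise $C^1$-diffeomorphisms with locally finitely many pieces. Then $G$ contains $F_2$ or is locally indicable. In particular, Linnell's conjecture holds for all subgroups of the groups $G_\rho$, and of the groups $\mathsf T(\varphi)$ with $\varphi$ infinite and minimal.
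\end{corollary}

Theorem \ref{thm:line} comes from a dynamical alternative on a compact space. Let $\varphi$ be a homeomorphism of a compact, metrizable, totally disconnected space $X$. Its \emph{suspension} is
\[
Y:=(X\times\R)/\langle\tau\rangle,\qquad \tau(x,t):=(\varphi x,t-1).
\]
We denote by $\G(\varphi)$ the group of maps $g(x,t)=(x,g_x(t))$, with $g_x\in\Homeo_+(\R)$, such that $g$ commutes with $\tau$ and $x\mapsto g_x|_{[0,1]}$ is locally constant. This group acts on $Y$ by homeomorphisms.

When $\varphi$ is infinite and minimal, the group $\PL(\varphi)$ of \cite{MBT} consists of those $g\in \G(\varphi)$ for which every $g_x$ is piecewise linear. The group $\mathsf T(\varphi)$ consists of those for which every $g_x$ is moreover dyadic.

\begin{dfn}
Two homeomorphisms $f_1,f_2$ of $Y$ form a \emph{Schottky pair} if there exist pairwise disjoint closed sets $U_1,U_2,V_1,V_2\subseteq Y$ such that $f_i(Y\setminus U_i)\subseteq V_i$ for $i=1,2$.
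\end{dfn}

\begin{theorem}\label{thm:weak}
Let $G$ be a subgroup of $\G(\varphi)$. If $G$ preserves no probability measure on $Y$, then $G$ contains $F_2$. If $\varphi$ is minimal, then exactly one of the following holds:
\begin{enumerate}
\item $G$ preserves a probability measure on $Y$;
\item $G$ contains a Schottky pair.
\end{enumerate}
\end{theorem}

When $X$ is a point, this is Margulis' theorem for orientation-preserving groups, and our argument gives a short proof of it. For piecewise linear groups we obtain a complete description of the subgroups that contain $F_2$.

\begin{corollary}\label{cor:PL}
Let $\varphi$ be infinite and minimal, and let $G$ be a subgroup of $\PL(\varphi)$. The following are equivalent:
\begin{enumerate}
\item $G$ does not contain $F_2$;
\item $G$ preserves a probability measure on $Y$;
\item $G$ has a normal subgroup $N$ such that $G/N$ embeds in $\R$ and every finitely generated subgroup of $N$ embeds in $\PL_+([0,1])$.
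\end{enumerate}
\end{corollary}

We next turn to random walks. Let $\G^1(\varphi)$ be the group of those $g\in\G(\varphi)$ for which every $g_x$ is a $C^1$-diffeomorphism. The random walk generated by a probability measure $\mu$ is $Z_n=g_n\cdots g_1$, where the $g_i$ are independent with law $\mu$.

\begin{theorem}\label{thm:prob}
Suppose that $\varphi$ has zero topological entropy. Let $\mu_1,\mu_2$ be finitely supported probability measures on $\G^1(\varphi)$ such that neither $\supp\mu_1$ nor $\supp\mu_2$ preserves a probability measure on $Y$. Let $(Z_n)$ and $(Z_n')$ be independent random walks generated by $\mu_1$ and $\mu_2$. Then there exists $\kappa>0$ such that
\[
\Prob\big(Z_n\text{ and }Z_n'\text{ freely generate a free group of rank }2\big)\ge 1-\frac1\kappa e^{-\kappa n}
\]
for all $n>0$. The same holds with $\mathsf T(\varphi)$ in place of $\G^1(\varphi)$ when $\varphi$ is infinite and minimal.
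\end{theorem}

The measures need not be symmetric, and their supports need not generate groups as semigroups. Hence Theorem \ref{thm:prob} also gives a weak Tits alternative for subsemigroups of $\G^1(\varphi)$ when $\varphi$ has zero entropy.

Let us comment on the method. On the circle, one contracts finitely many intervals and then moves finitely many points off one another. On the line, infinitely many intervals must be handled by a single element. A long word depends on a long stretch of the line, so correcting it at one place creates new patterns to be corrected.

For Theorem \ref{thm:weak} we avoid this by using only products of a \emph{fixed} number of powers of elements with fixed points. These products can be arbitrarily long as words, but they move points by a bounded amount and hence see only finitely many patterns. They converge to a step function, and they are flexible enough to move its values off its jumps. For Theorem \ref{thm:prob} we instead describe the attractor of a random word by $O(n)$ exponentially short intervals per unit length, and take a union bound over the patterns.

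\subsection{Sharpness of the results}
Thompson's group $F$ acts on each interval $[n,n+1]$ and thus embeds in $\mathcal F$. So the first case of Theorem \ref{thm:weak} cannot be replaced by virtual solvability. In the same way, every countable left-orderable group embeds in $\mathcal F$ with global fixed points. Hence the fixed point assumption in Theorem \ref{thm:line} and the regularity assumption in Corollary \ref{cor:linnell} cannot be dropped.

Our results fall short of a statement about all actions on the line, and they do not address the Ghys--Margulis alternative on manifolds of higher dimension. Local constancy is used in an essential way. If $g_x$ depends only continuously on $x$, a fixed point of $g_x$ can disappear under an arbitrarily small change of $x$, and the proof of Lemma \ref{lem:step} breaks down. We also do not know whether the entropy and $C^1$ assumptions in Theorem \ref{thm:prob} are needed.

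\subsection*{Organization of the paper.}
Section \ref{sec:prelim} fixes the notation and recalls the classical results that we use. Section \ref{sec:weak} proves Theorems \ref{thm:line} and \ref{thm:weak} and their corollaries. Section \ref{sec:random}, which is independent of Section \ref{sec:weak}, proves Theorem \ref{thm:prob}.

\section{Preliminaries}\label{sec:prelim}

We call each line $\{x\}\times\R$ a \emph{leaf}, and identify it with $\R$. Subsets of $Y$ are identified with $\tau$-invariant subsets of $X\times\R$. Fixed points of elements of $\G(\varphi)$ are always taken in $X\times\R$. We write $|I|$ for the length of an interval $I$.

Commutation with $\tau$ means that
\[
g_x(t+n)=g_{\varphi^n x}(t)+n \qquad (n\in\Z).
\]
Since $X$ is compact, each $g\in\G(\varphi)$ has bounded displacement $|g_x(t)-t|$. For every compact interval $J$, the map $x\mapsto g_x|_J$ is locally constant and takes finitely many values. In particular, $g_x\in\mathcal F$ for every $x$.

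\begin{dfn}
A \emph{grid} is a $\tau$-invariant set $A\subseteq X\times\R$ such that, writing $A_x:=\{t:(x,t)\in A\}$, the set $A_x\cap[0,1)$ is finite and is a locally constant function of $x$.
\end{dfn}

Grids are closed. Finite unions of grids are grids, and so are the images of grids under $\G(\varphi)$. For $\epsilon>0$ we put
\[
A^\epsilon:=\{(x,t): d(t,A_x)\le\epsilon\}.
\]
These are compact subsets of $Y$ that decrease to $A$ as $\epsilon\to0$.

We use the ping-pong lemma in the following form.

\begin{lem}\label{lem:pp}
Let $a,b$ be bijections of a set. Suppose that four nonempty, pairwise disjoint subsets $A_s$, indexed by the letters $s\in\{a^{\pm1},b^{\pm1}\}$, satisfy $s(A_{s'})\subseteq A_s$ whenever $s'\ne s^{-1}$. Then $a$ and $b$ freely generate a free group.
\end{lem}

\begin{proof}
Given a nonempty reduced word $s_k\cdots s_1$, choose a letter $s'\notin\{s_1^{-1},s_k\}$. The word sends $A_{s'}$ into the disjoint set $A_{s_k}$.
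\end{proof}

A Schottky pair satisfies this hypothesis with the sets $V_1,U_1,V_2,U_2$. It also preserves no probability measure $\nu$, since invariance would give $\nu(U_i)+\nu(V_i)\ge1$ for both $i=1$ and $i=2$.

Finally, we record four classical theorems.

\begin{thm}[H\"older; see \cite{Ghys}]\label{thm:holder}
A group acting freely on $\R$ by orientation-preserving homeomorphisms is isomorphic to a subgroup of $\R$.
\end{thm}

\begin{thm}[\cite{Thu}]\label{thm:thurston}
The group of germs at $0$ of $C^1$-diffeomorphisms of $[0,\infty)$ is locally indicable.
\end{thm}

\begin{thm}[\cite{BS}]\label{thm:BS}
The group $\PL_+([0,1])$ does not contain $F_2$.
\end{thm}

\begin{thm}[\cite{GS}]\label{thm:GS}
Thompson's group $T$ is topologically conjugate to a group of $C^\infty$-diffeomorphisms of the circle.
\end{thm}

\section{Weak Tits alternative}\label{sec:weak}

Let $G$ be a subgroup of $\G(\varphi)$, and let $N$ be the subgroup generated by the elements of $G$ that have a fixed point. It is normal in $G$, so the set $\Fix(N)$ of its global fixed points is closed and $G$-invariant. Our goal is the following dichotomy.

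\begin{prop}\label{prop:dich}
Suppose that $\varphi$ is minimal.
\begin{enumerate}
\item If $\Fix(N)\neq\emptyset$, then $G/N$ embeds in $\R$ and $G$ preserves a probability measure on $Y$.
\item If $\Fix(N)=\emptyset$, then $G$ contains a Schottky pair.
\end{enumerate}
\end{prop}

The first part is a standard argument.

\begin{proof}[Proof of Proposition \ref{prop:dich}(1)]
The statement is clear if $G=N$. Otherwise, choose a leaf that meets $\Fix(N)$, and let $E\subseteq\R$ be the intersection. The group $G/N$ acts freely on the closed set $E$, preserving the order. In particular, $E$ is unbounded in both directions.

Extend this action affinely over the components of $\R\setminus E$. The extended action is still free, since an element that fixes a point of a component also fixes its endpoints. By Theorem \ref{thm:holder}, $G/N$ embeds in $\R$. Thus $G$ acts on the nonempty compact set $\Fix(N)\subseteq Y$ through an abelian group, and preserves a probability measure there.
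\end{proof}

\subsection{Products of powers}
In this subsection we assume that $\varphi$ is minimal and that $\Fix(N)=\emptyset$. By the compactness of $Y$, there exist $g_1,\dots,g_k\in G$ such that each $g_i$ has a fixed point but they have no common fixed point.

The set of $x\in X$ such that $(g_i)_x$ has a fixed point in $[0,1]$ is open and nonempty. By minimality, every $\varphi$-orbit visits it with uniformly bounded gaps. Hence there exists $\ell>0$ such that every interval of length $\ell$ in every leaf contains a fixed point of each $g_i$.

It follows that the whole $\langle g_i\rangle$-orbit of a point stays within distance $\ell$ of that point. Let
\[
\mathcal B:=\{g_k^{n_k}\cdots g_1^{n_1}: n_1,\dots,n_k\ge1\}.
\]
We obtain the following uniformity, on which the proof rests.

\begin{quote}
$(\ast)$ Every $h\in\mathcal B$ has displacement at most $k\ell$. For each compact interval $J$ there is a finite clopen partition of $X$, \emph{independent of $h\in\mathcal B$}, such that $h_x|_J$ depends only on the piece containing $x$.
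\end{quote}

Indeed, $h_x|_J$ is determined by the exponents and by the restrictions of the $(g_i)_x$ to the closed $k\ell$-neighborhood of $J$.

\begin{lem}\label{lem:step}
There exist grids $A$ and $R$ such that, for every $\epsilon>0$, some $e\in\mathcal B$ satisfies $e(Y\setminus R^\epsilon)\subseteq A^\epsilon$.
\end{lem}

\begin{proof}
On each leaf, let $g_i^\infty(t):=\lim_{n\to\infty}g_i^n(t)$. This map is nondecreasing and has displacement at most $\ell$. It is the identity on $\Fix(g_i)$, and is constant on each component of the complement. Put
\[
e^\infty:=g_k^\infty\circ\cdots\circ g_1^\infty.
\]
Since the powers of the $g_i$ are continuous, we have
\begin{equation}\label{eq:iter}
e^\infty(t)=\lim_{n_k\to\infty}\cdots\lim_{n_1\to\infty}g_k^{n_k}\cdots g_1^{n_1}(t).
\end{equation}
Thus $e^\infty$ commutes with $\tau$ and also satisfies $(\ast)$.

Fix a leaf. For $0\le j\le k$, let $I_j$ be the image of $g_j^\infty\circ\cdots\circ g_1^\infty$, and let $E_j$ be the set of common fixed points of $g_1,\dots,g_j$, with $I_0=E_0=\R$. We claim that every accumulation point of $I_j$ belongs to $E_j$.

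This is trivial for $j=0$. For $j\geq 1$, suppose that distinct points $g_j^\infty(t_n)$ converge to $s$, where $t_n\in I_{j-1}$. The $t_n$ are distinct and bounded. After passing to a subsequence, they converge monotonically to a point $t$, which lies in $E_{j-1}$ by induction. By symmetry we may assume that $t_n$ decreases to $t$.

As the values $g_j^\infty(t_n)$ are distinct, $g_j^\infty$ is not constant on any interval $(t,t+\delta)$. Hence the fixed points of $g_j$ accumulate on $t$ from the right, and $t\in E_j$. For each fixed point $t'>t$ of $g_j$, we have $t\le g_j^\infty(t_n)\le t'$ for all large $n$. Therefore $s=t$, which proves the claim.

Since $E_k=\emptyset$, the image of $e^\infty$ is locally finite in each leaf. So $e^\infty$ is a nondecreasing step function, with finitely many values and finitely many discontinuities on each bounded interval. Let $A$ be its image, and let $R$ be the set of its discontinuities along the leaves. Both are grids by $(\ast)$.

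Now let $\epsilon>0$, and choose an integer $q\ge1/\epsilon$. By \eqref{eq:iter}, choosing $n_k,n_{k-1},\dots,n_1$ in this order, we find $e\in\mathcal B$ such that
\[
|e_x(j/q)-e^\infty_x(j/q)|\le\epsilon\qquad(x\in X,\ 0\le j\le q).
\]
This is possible because, by $(\ast)$, these are only finitely many conditions.

Let $(x,t)\notin R^\epsilon$. By $\tau$-invariance we may assume that $t\in[j/q,(j+1)/q]$ with $0\le j<q$. This interval misses $R_x$, so $e_x^\infty$ takes a constant value $a\in A_x$ on it. The monotonicity of $e_x$ now gives $|e_x(t)-a|\le\epsilon$.
\end{proof}

The next lemma plays the role that B.~H.~Neumann's lemma on finite sets plays in \cite{Mar,Choi}.

\begin{lem}\label{lem:sep}
For any two grids $A$ and $R$, there exists $h\in\mathcal B$ such that $hA\cap R=\emptyset$.
\end{lem}

\begin{proof}
Choose $n_1,\dots,n_k$ independently and uniformly from $\{1,\dots,M\}$, and let $h=g_k^{n_k}\cdots g_1^{n_1}$. By $\tau$-invariance, we need to avoid the events
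\[
h_x(t)\in R_x\cap[-k\ell,1+k\ell]\qquad\big(x\in X,\ t\in A_x\cap[0,1)\big).
\]
By $(\ast)$ and the definition of a grid, there are only finitely many distinct such events, and their number is bounded independently of $M$. Let $m$ be an upper bound for the cardinalities of the sets $R_x\cap[-k\ell,1+k\ell]$.

Fix $(x,t)$, and let $i$ be the least index such that $g_i$ moves $(x,t)$. Then
\[
h(x,t)=g_k^{n_k}\cdots g_i^{n_i}(x,t).
\]
Once the other exponents are fixed, this is an injective function of $n_i$. Hence each event has probability at most $m/M$, and for large $M$ some choice of exponents avoids them all.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich}(2)]
Let $A$ and $R$ be as in Lemma \ref{lem:step}. We arrange four disjoint sets as in the final step of the proof on the circle \cite[Section 3]{Choi}. By Lemma \ref{lem:sep}, we can successively choose $u,v,w\in G$ such that
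\[
uA\cap R=\emptyset,\qquad v(R\cup uA)\cap R=\emptyset,\qquad wA\cap(R\cup uA\cup v^{-1}R)=\emptyset.
\]
The grids $R$, $uA$, $v^{-1}R$ and $wA$ are then pairwise disjoint. By compactness, so are
\[
U_1:=R^\epsilon,\qquad V_1:=u(A^\epsilon),\qquad U_2:=v^{-1}(R^\epsilon),\qquad V_2:=w(A^\epsilon)
\]
for small $\epsilon$. Take $e$ from Lemma \ref{lem:step} for this $\epsilon$. Then $(ue,\,wev)$ is a Schottky pair associated with these sets.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:line} and \ref{thm:weak}}
We will use the fact that a group contains $F_2$ whenever one of its quotients does.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
For minimal $\varphi$, one of the two cases holds by Proposition \ref{prop:dich}. We saw in Section \ref{sec:prelim} that they exclude each other.

In general, choose a minimal subset $X_0\subseteq X$. If $G$ preserves no probability measure on $Y$, then it preserves none on the suspension of $X_0$. Hence its image in $\G(\varphi|_{X_0})$ contains a Schottky pair, and $G$ contains $F_2$.
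\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $S$ be a finite symmetric generating set of $G$. Label each $n\in\Z$ by the tuple
\[
\big((s(\cdot+n)-n)|_{[0,1]}\big)_{s\in S}.
\]
This is a sequence over a finite alphabet. Let $X$ be a minimal subset of its orbit closure under the shift $\varphi$. For $x=(x_n)_{n\in\Z}\in X$ and $s\in S$, define
\[
s_x(t):=n+x_n^s(t-n)\qquad(t\in[n,n+1]),
\]
where $x_n^s$ is the $s$-component of $x_n$.

On every bounded interval, the tuple $(s_x)_{s\in S}$ agrees with the conjugate of the original tuple by some integer translation. Since the generators have bounded displacement, the $s_x$ are homeomorphisms that satisfy all the relations of $G$. They also have no common fixed point. We thus obtain a homomorphism $G\to\G(\varphi)$ whose image $\bar G$ has no global fixed point.

Apply Proposition \ref{prop:dich} to $\bar G$. In case (2), $G$ contains $F_2$. In case (1), $N$ has a global fixed point while $\bar G$ has none. Then $\bar G/N$ is a nontrivial finitely generated subgroup of $\R$, so it surjects onto $\Z$.
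\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linnell}]
Suppose that $G$ does not contain $F_2$, and let $H$ be a nontrivial finitely generated subgroup. If $H$ has no global fixed point, then it surjects onto $\Z$ by Theorem \ref{thm:line}. Otherwise, some component of $\R\setminus\Fix(H)$ has a finite endpoint. The one-sided germs of $H$ at this endpoint form a nontrivial finitely generated group of $C^1$ germs, which surjects onto $\Z$ by Theorem \ref{thm:thurston}.

For the last statement, $\mathsf T(\varphi)$ acts faithfully on any leaf by minimality, and this action is by piecewise linear elements of $\mathcal F$. The groups $G_\rho$ embed in groups $\mathsf T(\varphi)$ with $\varphi$ minimal \cite{MBT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PL}]
Theorem \ref{thm:weak} shows that (1) implies (2).

Assume (2). Then $G$ has no Schottky pair, so Proposition \ref{prop:dich} shows that $\Fix(N)\ne\emptyset$ and that $G/N$ embeds in $\R$. Let $H\le N$ be finitely generated. As before, local constancy and minimality imply that $\Fix(H)$ meets every leaf with uniformly bounded gaps.

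For $x\in X$, let $J_x$ be the smallest interval containing $[0,1]$ whose endpoints are fixed by $H$ in the leaf of $x$. The interval $J_x$ and the action of $H$ on it are locally constant in $x$. An element that is trivial on every $J_x$ is trivial, by commutation with $\tau$. Hence $H$ embeds in a finite product of groups $\PL_+(J_x)$, and therefore in $\PL_+([0,1])$. This proves (3).

Finally, assume (3). If $G$ contained $F_2$, then $N$ would contain its commutator subgroup, and hence a copy of $F_2$. This contradicts Theorem \ref{thm:BS}, so (1) holds.
\end{proof}

\section{Random walks}\label{sec:random}

For $g\in\G^1(\varphi)$ and a point $y\in Y$ represented by $(x,t)$, we write $Dg(y):=g_x'(t)$. The function $\log Dg$ is continuous on $Y$, and uniformly continuous along the leaves.

We call a finitely supported probability measure $\mu$ on $\G^1(\varphi)$ \emph{non-elementary} if $\supp\mu$ preserves no probability measure on $Y$. In that case the law $\check\mu$ of $g^{-1}$, for $g\sim\mu$, is also non-elementary.

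\subsection{Contraction on average}
The following lemma is a version for $Y$ of Baxendale's theorem on negative Lyapunov exponents \cite{Bax}. We derive it from a spectral gap on the leaves.

\begin{lem}\label{lem:exp}
Let $\mu$ be non-elementary. Then there exists $k>0$ such that $\E\log DZ_k(y)\le-1$ for all $y\in Y$.
\end{lem}

\begin{proof}
Let $\lambda:=\frac12(\delta_{\mathrm{id}}+\mu)$. For $x\in X$, consider the unitary representation on $L^2(\R)$ given by
\[
\pi_x(g)\xi:=(\xi\circ g_x^{-1})\cdot\sqrt{(g_x^{-1})'}.
\]
We first claim that $\rho:=\sup_x\|\pi_x(\lambda)\|<1$. For a unit vector $\xi$, we have
\[
\|\pi_x(\lambda)\xi\|^2=1-\frac12\sum_{g,h}\lambda(g)\lambda(h)\,\|\pi_x(g)\xi-\pi_x(h)\xi\|^2.
\]
If $\rho=1$, there are therefore points $x_j$ and unit vectors $\xi_j$ such that $\|\pi_{x_j}(g)\xi_j-\xi_j\|\to0$ for every $g\in\supp\mu$. Push the probability measure $|\xi_j|^2dt$ from the leaf of $x_j$ to $Y$. These measures are asymptotically invariant in total variation, so any weak-$*$ limit of them is invariant under $\supp\mu$. This contradiction proves the claim.

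Next, let $\nu$ be an ergodic $\mu$-stationary measure on $Y$. It is also an ergodic $\lambda$-stationary measure. We show that
\[
\chi:=\iint\log Dg(y)\,d\lambda(g)\,d\nu(y)<0.
\]
Suppose that $\chi\ge0$, and fix $\epsilon>0$ with $e^{-2\epsilon}>\rho$. Let $(W_n)$ be the random walk generated by $\lambda$. By the ergodic theorem, there exist $y=(x,t)$ and $C>0$ such that the event
\begin{equation}\label{eq:birk}
|\log DW_j(y)-\chi j|\le\epsilon j+C\quad\text{for all }j\ge0
\end{equation}
has probability at least $1/2$.

Choose $\delta\in(0,1)$ such that, for each $g\in\supp\lambda$, the function $\log Dg$ varies by at most $\epsilon$ on leaf intervals of length $\delta$. Let $I$ be the interval centered at $t$ with
\[
|I|=\delta e^{-C-(\chi+2\epsilon)n}.
\]
On the event \eqref{eq:birk}, induction on $j\le n$ shows that $|W_jI|\le\delta$, and that $\log DW_j$ differs from $\log DW_j(y)$ by at most $\epsilon j$ on $I$. In particular, $DW_n\ge e^{(\chi-2\epsilon)n-C}$ on $I$.

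Since the steps have bounded displacement, $W_nI$ always lies in a deterministic interval $K$ of length $O(n)$. Hence
\[
\rho^n|I|^{1/2}|K|^{1/2}\ge\langle\pi_x(\lambda)^n1_I,1_K\rangle=\E\int_I\sqrt{DW_n}\ \ge\ \frac12|I|\,e^{((\chi-2\epsilon)n-C)/2}.
\]
This gives $\rho^n|K|^{1/2}\ge\frac12\delta^{1/2}e^{-C-2\epsilon n}$, which is false for large $n$. Thus $\chi<0$.

By ergodic decomposition, $\iint\log Dg\,d\mu\,d\nu<0$ for every $\mu$-stationary probability measure $\nu$. If the lemma failed, there would be points $y_k$ with $\E\log DZ_k(y_k)>-1$ for every $k$. Any weak-$*$ limit of
\[
\frac1k\sum_{j<k}\mu^{*j}*\delta_{y_k}
\]
would then be a stationary measure for which this integral is nonnegative, a contradiction.
\end{proof}

We pass from derivatives to intervals by the usual moment argument.

\begin{lem}\label{lem:moment}
Let $\mu$ range over a finite set of non-elementary measures. There exist $\alpha,c,C>0$ and $\epsilon_0\in(0,1)$ such that the following holds for each of them. For a leaf interval $I$ with $|I|\le\epsilon_0$, let $\sigma_I:=\inf\{j:|Z_jI|>\epsilon_0\}$. Then
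\begin{equation}\label{eq:moment}
\E\big[|Z_nI|^\alpha\,1_{\{\sigma_I\ge n\}}\big]\le Ce^{-cn}|I|^\alpha\qquad(n\ge0).
\end{equation}
\end{lem}

\begin{proof}
Take $k$ from Lemma \ref{lem:exp}, and let $b$ be a bound for $|\log DZ_k|$. Recall that $e^u\le1+u+u^2$ for $|u|\le1$. For all sufficiently small $\alpha$, this gives
\[
\E\big[DZ_k(y)^\alpha\big]\le1-\alpha+\alpha^2b^2\le e^{-\alpha/2}\qquad(y\in Y).
\]
Choose $\epsilon_0$ such that $\log DZ_k$ always varies by at most $1/4$ on leaf intervals of length $\epsilon_0$. Then
\[
\E|Z_kI|^\alpha\le e^{-\alpha/4}|I|^\alpha\quad\text{whenever }|I|\le\epsilon_0.
\]
Iterating with the Markov property gives \eqref{eq:moment} when $k$ divides $n$. The remaining fewer than $k$ steps change lengths by a bounded factor. As $\alpha$ and $\epsilon_0$ may be taken arbitrarily small, one choice works for finitely many measures.
\end{proof}

\subsection{Attracting intervals}
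From now on, let $\mu_1,\mu_2\,$ be as in Theorem \ref{thm:prob}. We work on one fixed leaf, identified with $\R$. We fix the constants of Lemma \ref{lem:moment} for the four measures $\mu_1,\mu_2,\check\mu_1,\check\mu_2$. Implied constants below do not depend on $n$ or on the intervals considered.

By \eqref{eq:moment}, every interval $J$ with $|J|\le\epsilon_0$ satisfies
\[
\Prob(\sigma_J=j)\le C\epsilon_0^{-\alpha}e^{-cj}|J|^\alpha.
\]
We can therefore fix an integer $q$ such that $\eta:=1/q\le\epsilon_0/2$ and
\begin{equation}\label{eq:restart}
\E\big[e^{c\sigma_J/2}\,1_{\{\sigma_J<\infty\}}\big]\le\frac12\quad\text{whenever }|J|=2\eta.
\end{equation}
If $|K|\le\eta$ and $j$ is the first time at which $|Z_jK|>\eta$, then $\sigma_K\ge j$. Summing \eqref{eq:moment} over $j$ gives
\begin{equation}\label{eq:escape}
\Prob\big(|Z_jK|>\eta\text{ for some }j\big)=O(|K|^\alpha).
\end{equation}

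Let
\[
\mathcal J:=\{[i\eta,(i+2)\eta]:i\in\Z\}.
\]
Given $n$, define $r>0$ by $r^\alpha=e^{-cn/8}$. We assume that $n$ is large enough that $3r\le\eta$.

\begin{dfn}
A \emph{half-word} is a sequence $u=(g_1,\dots,g_m)$ with $m\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$. It acts as $g_m\cdots g_1$. An \emph{attracting interval} of $u$ is an interval of length at most $r$ that has the form
\[
g_m\cdots g_{j+1}(J),\qquad J\in\mathcal J,\quad 0\le j\le m/2.
\]
We denote by $A(u)$ the union of the attracting intervals of $u$. A \emph{random half-word} is one whose entries are independent and all have the same law, which is one of $\mu_1,\mu_2,\check\mu_1,\check\mu_2$.
\end{dfn}

\begin{lem}\label{lem:capture}
Let $u$ be a random half-word, and let $K$ be a fixed closed interval with $|K|\le r$. Outside an event of probability $O(r^\alpha)$, we have
\[
u(K)\subseteq A(u)\qquad\text{and}\qquad K\cap A(u)=\emptyset.
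\]
\end{lem}

\begin{proof}
Extend $u=(g_1,\dots,g_m)$ to an infinite independent sequence, and let $Z_j=g_j\cdots g_1$. Let $y$ be the left endpoint of $K$. For each $j$, let $J_j$ be the leftmost member of $\mathcal J$ that contains $[Z_jy,Z_jy+\eta]$. It depends only on $g_1,\dots,g_j$.

We define stopping times by $T_0:=0$ and, if $T_i<\infty$,
\[
T_{i+1}:=\inf\{j>T_i:|g_j\cdots g_{T_i+1}(J_{T_i})|>\epsilon_0\}.
\]
By \eqref{eq:restart} and the strong Markov property,
\[
\E\big[e^{cT_i/2}1_{\{T_i<\infty\}}\big]\le2^{-i}.
\]
Hence there is almost surely a last finite $T_i$, which we call $T$, and $\E e^{cT/2}\le2$. In particular,
\[
\Prob(T>m/2)\le2e^{-cm/4}=O(r^\alpha).
\]

Fix $j\le m/2$. If $T=j$, then the successive images of $J_j$ never have length greater than $\epsilon_0$. Applying \eqref{eq:moment} conditionally on $g_1,\dots,g_j$, we get
\[
\Prob\big(T=j\text{ and }|g_m\cdots g_{j+1}(J_j)|>r\big)\le Cr^{-\alpha}e^{-c(m-j)}.
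\]
The sum of these bounds over $j\le m/2$ is $O(r^{-\alpha}e^{-cn/4})=O(r^\alpha)$. So, outside an event of probability $O(r^\alpha)$, the interval $g_m\cdots g_{T+1}(J_T)$ is an attracting interval of $u$.

By \eqref{eq:escape}, outside another such event we have $|Z_jK|\le\eta$ for all $j$. Then $Z_TK\subseteq J_T$, and therefore $u(K)\subseteq A(u)$.

For the second assertion, let $K^+$ be the closed $r$-neighborhood of $K$. If $K$ meets an attracting interval $g_m\cdots g_{j+1}(J)$, then $K^+$ contains that interval. Consequently
\[
g_{j+1}^{-1}\cdots g_m^{-1}(K^+)\supseteq J,
\]
and the left-hand side has length greater than $\eta$. By \eqref{eq:escape}, applied to the walk with steps $g_m^{-1},g_{m-1}^{-1},\dots,g_1^{-1}$, this happens for some $j$ with probability $O(r^\alpha)$.
\end{proof}

The next lemma treats all the attracting intervals on the line at once. It is the only place where we use the entropy assumption.

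\begin{lem}\label{lem:union}
Let $u$ and $v$ be independent random half-words. Outside an event of probability $O(e^{-cn/10})$, we have
\[
v\big(A(u)\big)\subseteq A(v)\qquad\text{and}\qquad A(u)\cap A(v)=\emptyset.
\]
\end{lem}

\begin{proof}
Let $S$ be the union of the supports of the four measures, and let $D\geq 1$ be an integer that bounds the displacements of its elements. Put $L:=4Dn+5$. The \emph{pattern} of an integer $l$ is the tuple
\[
\big((s(\cdot+l)-l)|_{[-L,L]}\big)_{s\in S}.
\]
Choose a finite clopen partition of $X$ on whose pieces all the maps $x\mapsto s_x|_{[0,1]}$, $s\in S$, are constant. A pattern is determined by an itinerary of length $2L$ for $\varphi$ with respect to this partition. Since $\varphi$ has zero entropy, the number of patterns is $e^{o(n)}$.

For $l\in\Z$, consider the attracting intervals $K$ of $u$ that arise from members of $\mathcal J$ with left endpoint in $[l,l+1)$. There are at most $q(n+1)$ of them. Let $B_l$ be the event that one of these $K$ satisfies $v(K)\not\subseteq A(v)$ or $K\cap A(v)\ne\emptyset$. Conditioning on $u$ and applying Lemma \ref{lem:capture} to $v$, we obtain
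\[
\Prob(B_l)=O(nr^\alpha).
\]

The intervals $K$ and $v(K)$ lie within distance $2Dn+2$ of $l$. The attracting intervals of $v$ that meet them, together with the trajectories that produce these intervals, lie in $[l-L,l+L]$. Moreover, $\mathcal J$ is invariant under integer translations. Hence $B_l$ and $B_{l'}$ are the same event whenever $l$ and $l'$ have the same pattern. We conclude that
\[
\Prob\Big(\bigcup_{l\in\Z}B_l\Big)\le e^{o(n)}\,O(ne^{-cn/8})=O(e^{-cn/10}).\qedhere
\]
\end{proof}

\subsection{Probabilistic Tits alternative}
Cutting each word into independent halves is a familiar device in this subject; see \cite{Aou,GV,Choi}.

\begin{proof}[Proof of Theorem \ref{thm:prob}]
Write
\[
a:=Z_n=v_1u_1,\qquad b:=Z_n'=v_2u_2,
\]
where $u_1,v_1,u_2,v_2$ are independent random half-words. For $u=(g_1,\dots,g_m)$, let $\check u:=(g_m^{-1},\dots,g_1^{-1})$. This is again a random half-word.

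Each letter $s\in\{a^{\pm1},b^{\pm1}\}$ factors as $s=s^+s^-$, where
\[
(s^+,s^-)=(v_1,u_1),\quad(\check u_1,\check v_1),\quad(v_2,u_2),\quad(\check u_2,\check v_2)
\]
for $s=a,\ a^{-1},\ b,\ b^{-1}$ respectively. Observe that:
\begin{enumerate}
\item $s^+$ and $s^-$ are independent for each $s$;
\item $(s')^+$ and $s^-$ are independent whenever $s'\ne s^{-1}$;
\item the four half-words $s^+$ are independent.
\end{enumerate}

Put $A_s:=A(s^+)$. We apply Lemma \ref{lem:union} to these finitely many independent pairs, and Lemma \ref{lem:capture} with $K=\{0\}$ to each $s^+$. Outside an event of probability $O(e^{-cn/10})$, the four sets $A_s$ are nonempty and pairwise disjoint, and
\[
s(A_{s'})=s^+s^-\big(A((s')^+)\big)\subseteq s^+\big(A(s^-)\big)\subseteq A_s\qquad(s'\ne s^{-1}).
\]
By Lemma \ref{lem:pp}, $a$ and $b$ then freely generate a free group. This proves the estimate for large $n$. Decreasing $\kappa$ makes it hold for all $n$.

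It remains to treat $\mathsf T(\varphi)$. By Theorem \ref{thm:GS}, there is $h\in\Homeo_+(\R)$, commuting with the unit translation, that conjugates the lifts of elements of $T$ to $C^\infty$-diffeomorphisms. Near each point, a dyadic piecewise linear homeomorphism of $\R$ agrees with such a lift. Hence $(x,t)\mapsto(x,h(t))$ conjugates $\mathsf T(\varphi)$ into $\G^1(\varphi)$. This conjugacy descends to a homeomorphism of $Y$, so it preserves the hypotheses of the theorem, and the first part applies.
\end{proof}

\end{document}
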